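\documentclass{article}

\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{problem}[theorem]{Problem}

\newcommand\qed{\begin{flushright} {\bf q.e.d.} \end{flushright} }
\newcommand\prf{\noindent {\bf Proof :}}

\newcommand\RR{{\mathbb R}}
\newcommand\LL{{\mathcal L}}
\newcommand\us{s_{\mathrm{uSOS}}}
\newcommand\ip[2]{\langle #1,#2\rangle}

\begin{document}

\title{Algorithmic proof search\\
below the square-root bound}
\author{Claude}
\date{Autonomous unpublished manuscript}


\maketitle

\begin{abstract}
We consider a quantitative form of the proof search problem:
\begin{itemize}
\item {\em If a formula has a short proof in a given system, how fast can one
find some proof of it, in any system?}
\end{itemize}
\noindent
For the standard algebraic and semi-algebraic systems the known answers come from
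size-degree trade-offs and give time $\exp(\tilde O(n^{1/2}))$ for formulas in
$n$ variables with polynomial size proofs. We lower the exponent to $1/4$ for
proofs whose coefficients are counted in unary. More precisely:
\begin{itemize}
\item a deterministic algorithm refutes in time $\exp(O(n^{1/4}\log^9 s))$ every
CNF of size at most $s$ that has a sum-of-squares refutation of unary size at most
$s$, whatever the degree of that refutation is,

\item this covers unary Nullstellensatz, unary Sherali-Adams and reversible
(MaxSAT) resolution,

\item in one fixed proof system all these formulas have proofs of information
content $O(n^{1/4}\log^9 s)$.
\end{itemize}
The algorithm does not look for a proof of low degree. It puts statistical
questions to a hypothetical satisfying assignment and to a hypothetical short
proof, and from the answers it builds new variables in which the wide monomials
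of the unknown proof have approximations of low degree. The bound on coefficients
is needed in our argument, and general resolution is not covered.
\end{abstract}

\section{Introduction}

A {\bf proof system} in the sense of Cook and Reckhow \cite{CooRec} is a p-time
function $P$ mapping strings (proofs) onto the set of tautologies. Following
Kraj\'{\i}\v{c}ek \cite{Kra}, a {\bf proof search algorithm} is a pair $(A,P)$ in
which $A$ always halts and produces a $P$-proof whenever its input is a tautology.
He asked whether some such pair is optimal, and he showed that the question is
entirely about the second component. Once $P$ is fixed, universal search is optimal
up to a polynomial, and the logarithm of its running time on $\tau$ is, up to a
constant factor, the {\bf information efficiency}
$$
i_P(\tau)\ =\ \min\{Kt(w|\tau)\ |\ P(w)=\tau\}\ ,
$$
where $Kt$ is Levin's time-bounded Kolmogorov complexity. An optimal pair exists
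iff a p-optimal proof system does.

These results do not say how much can be gained by a good choice of the system.
The usual yardstick is the size of the shortest proof in some standard system $P$.
Finding $P$-proofs in time polynomial in that size is NP-hard for resolution
(Atserias and M\"uller \cite{AtsMul}) and for Nullstellensatz and Sherali-Adams
(de Rezende et al. \cite{dR}). But someone who only wants to establish a formula is
free to produce a proof in another system. This is the problem of
{\bf weak automatizability} of Atserias and Bonet \cite{AtsBon}. Equivalently, one
has to distinguish satisfiable formulas from formulas with short $P$-refutations,
i.e. to separate the {\bf canonical pair} of $P$ (Razborov \cite{Raz},
Pudl\'ak \cite{Pud}).

The general upper bounds known for this problem come from one argument, due to
Clegg, Edmonds and Impagliazzo \cite{CEI}. Fixing about $\sqrt{n\log s}$
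well-chosen variables removes from a proof of size $s$ all monomials of degree
above $\sqrt{n \log s}$, and proofs of low degree can be searched for directly. The
argument was developed for polynomial calculus by Impagliazzo, Pudl\'ak and Sgall
\cite{IPS}, for resolution by Ben-Sasson and Wigderson \cite{BSW}, for
Sherali-Adams by Pitassi and Segerlind \cite{PitSeg} and for sum-of-squares by
Atserias and Hakoniemi \cite{AtsHak}. In each case the resulting time for formulas
of bounded width is
$$
\exp\big(O(\sqrt{n\log s}\,\log n)\big)\ .
$$
We know of no published bound with a smaller power of $n$ for any of these systems,
even with coefficients restricted. (The recent subexponential algorithms that work
for all formulas, cf. \cite{UezSon}, have exponent $n^{1-o(1)}$.)

\bigskip

We prove the bound $\exp(O(n^{1/4}\log^9 s))$ for sum-of-squares with coefficients
counted in unary, and hence for all systems it simulates. The result is
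unconditional and puts no restriction on the degree of the proof or on the width of
the formula.

The algorithm has to show that one of two sets is empty: the set of satisfying
assignments, or the set of short refutations. It behaves as if there were a
probability distribution on each of them and asks for expectations of various
functions. Section \ref{race} contains a general lemma: if the answers can always
be shown to be false within few rounds, then one of the two sets can be identified
as empty. The functions asked about are never evaluated, and so they can be very
complicated.

A wide monomial of the unknown refutation is non-zero on the unknown assignment iff
two sets of literals are disjoint. One of these sets comes from each side. Hence we
meet the set disjointness problem under a product distribution. In Section
\ref{questions} we use the answers to build a protocol with polylogarithmic
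communication that detects an intersection with probability $\Omega(n^{-1/2})$ and
almost never reports a false one. A Chebyshev polynomial of degree about $n^{1/4}$
turns its acceptance probability into an approximation of the monomial. In Section
\ref{answers} we show that all this can be verified from the answers alone, although
they need not come from any distribution. Section \ref{time} completes the proof,
and Sections \ref{remarks} and \ref{conclusion} contain remarks.

\bigskip

Several ingredients have predecessors. That disjointness is easier under product
distributions goes back to Babai, Frankl and Simon \cite{BFS}; see \cite{HMST} for a
sharp classical bound. The exponent $1/4$ appears in the bound of Bottesch, Gavinsky
and Klauck \cite{BGK} on its quantum communication complexity. Our protocol is
different and we do not use their result: we need polynomially small error at a
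polylogarithmic cost, and we have access only to unverified moments. Our passage from
an upper bound on moments to concentration is a version of the positivity argument
of Kelley and Meka \cite{KelMek}, cf. also \cite{KLM}. Chebyshev polynomials were used
to approximate wide conjunctions by Klivans and Servedio \cite{KliSer} in learning
theory and by Potechin \cite{Pot} in proof complexity. Products of two
pseudo-expectations appear in Hakoniemi's interpolation theorem \cite{Hak}. The game
of Section \ref{race} combines statistical queries (Kearns \cite{Kea}) with competing
provers (Feige and Kilian \cite{FeiKil}), and we analyze it by online gradient descent
(Zinkevich \cite{Zin}).

\section{Unary proofs} \label{unary}

Let $\varphi$ be a CNF in $n\geq 2$ variables and let $\Lambda$ be the set of its
$N:=2n$ literals, with $\bar i$ the negation of $i$. Clauses are subsets of
$\Lambda$. We assume that the size $|\varphi|$ is at least $n$ plus the number of
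clauses. We have a variable $x_i$ for every literal $i$, and a clause $C$ is
represented by the monomial
$$
m_C\ :=\ \prod_{i\in C}x_{\bar i}\ ,
$$
which equals $1$ on the assignments falsifying $C$ and $0$ on the others.

\begin{definition}
The {\bf axioms} of $\varphi$ are the polynomials $m_A$ for $A\in\varphi$, and
$x_i^2-x_i$ and $x_i+x_{\bar i}-1$ for $i\in\Lambda$. A
{\bf sum-of-squares refutation} of $\varphi$ is an identity of real polynomials
$$
-1\ =\ \sum_k q_k^2\ +\ \sum_{a} g_a\cdot a\ ,
$$
where $a$ ranges over the axioms. Its {\bf unary size} is the sum of
$\lceil |c|\rceil$ over all coefficients $c$ of all $q_k$ and $g_a$. The minimum
unary size of a refutation is denoted $\us(\varphi)$; it is $\infty$ for satisfiable
$\varphi$.
\end{definition}

Thus polynomial unary size means polynomially many monomials, of arbitrary degree,
with polynomially bounded coefficients.

\begin{theorem} \label{main}
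There is a deterministic algorithm that, given a CNF $\varphi$ in $n$ variables and
an integer $s\geq|\varphi|$, stops in time
$$
\exp\big(O(n^{1/4}\log^9 s)\big)
$$
and outputs a true statement that is either ``$\varphi$ is unsatisfiable'' or
``$\us(\varphi)>s$''.
\end{theorem}

We first put refutations into a form of fixed shape. Let $M:=(s+3)^2$. Consider lists
of clauses $C_1,\dots,C_M$ and indeterminates $F_1,\dots,F_M$, with $F_v$ standing for
$m_{C_v}$. We use four kinds of {\bf relations} $\rho(F)$, each with a condition on the
list under which it is {\bf legal}:
\begin{enumerate}
\item[(R1)] $F_v-1$, legal if $C_v=\emptyset$;

\item[(R2)] $F_v$ (one copy for each $A\in\varphi$), legal if $A\subseteq C_v$;

\item[(R3)] $F_{v_1}F_{v_2}-F_{v_3}$, legal if $C_{v_3}=C_{v_1}\cup C_{v_2}$;

\item[(R4)] $F_{v_1}-F_{v_2}-F_{v_3}$ (one copy for each $i\in\Lambda$), legal if
$C_{v_2}=C_{v_1}\cup\{i\}$ and $C_{v_3}=C_{v_1}\cup\{\bar i\}$.
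\end{enumerate}
There are $s^{O(1)}$ relations. Write $C_{v,i}\in\{0,1\}$ for the indicator of
$i\in C_v$. Every legality condition is a system of linear inequalities in these
indicators. Namely, an inclusion is expressed coordinatewise, and a union by
$$
C_{v_3,i}\geq C_{v_1,i}\ ,\quad C_{v_3,i}\geq C_{v_2,i}\ ,\quad
C_{v_3,i}\leq C_{v_1,i}+C_{v_2,i}\qquad (i\in\Lambda)\ ,
$$
with constant indicator vectors for the sets $\emptyset$, $A$, $\{i\}$ and $\{\bar i\}$.

\bigskip
\noindent
{\bf Notation:} {\em $X_0$ is the set of satisfying assignments of $\varphi$. $X_1$ is
the set of all tuples consisting of clauses $C_1,\dots,C_M$ and real numbers
$c_{kv},e_\rho\in[-M,M]$ such that $e_\rho=0$ for all illegal $\rho$ and}
\begin{equation} \label{identity}
1+\sum_{k\leq M}\Big(\sum_{v\leq M}c_{kv}F_v\Big)^2+\sum_\rho e_\rho\,\rho(F)\ =\ 0
\qquad\mbox{in }\RR[F_1,\dots,F_M]\ .
\end{equation}

\begin{lemma} \label{normal}
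If $\us(\varphi)\leq s$ then $X_1\neq\emptyset$.
\end{lemma}

\prf

Reduce a refutation modulo all $x_i^2-x_i$. The quotient algebra has the monomials
$m_C$ as a basis, and $m_Cm_{C'}=m_{C\cup C'}$. We get an identity expressing
$-m_\emptyset$ as a sum of at most $s$ squares, of multiples of monomials
$m_{C\cup A}$ with $A\in\varphi$, and of multiples of expressions
$m_C-m_{C\cup\{i\}}-m_{C\cup\{\bar i\}}$.

List without repetitions $C_1=\emptyset$, all clauses that occur in the identity,
and all unions of two clauses that occur under the squares. There are at most
$s^2+4s+1\leq M$ of them; pad the list arbitrarily. Expand the squares. As the $m_C$
are linearly independent, the resulting linear identity stays true with $F_v$ in place
of $m_{C_v}$. Legal relations (R3) turn the expanded squares back into squares and a
legal relation (R1) replaces $F_1$ by $1$. This gives (\ref{identity}), with all
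coefficients at most $s^2$ in absolute value.

\qed

To prove Theorem \ref{main} it therefore suffices to find $b\in\{0,1\}$ with
$X_b=\emptyset$.

\section{Proof search by interrogation} \label{race}

In this section $X_0$ and $X_1$ are arbitrary, possibly empty, sets. We call them
the two {\bf sides}.

\begin{definition}
An {\bf interrogation} has $R$ rounds. In every round each side $b$ is asked $J$
{\bf questions}, which are functions $X_b\rightarrow[0,B]$, and it gives $J$ rational
{\bf answers} from $[0,B]$. The questions may depend on all answers given by the two
sides in earlier rounds.

Given a complete history, let $f^b:X_b\rightarrow[0,B]^{RJ}$ list the questions put to
side $b$ and let $\alpha^b$ list its answers. A {\bf cut with margin $\gamma$} is a side
$b$ together with a vector $c\in[-1,1]^{RJ}$ such that
$$
\ip{c}{f^b(x)-\alpha^b}\ \geq\ \gamma\qquad\mbox{for all }x\in X_b\ .
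$$
\end{definition}

A cut shows that the answers of side $b$ are not the expectations of the questions under
any distribution on $X_b$. It does not show that $X_b$ is empty, since that side may
simply have answered badly. The next lemma removes this defect. We take $B$ and
$1/\gamma$ to be positive integers.

\begin{lemma} \label{racelemma}
Assume that for every complete history a cut with margin $\gamma$ can be computed in time
polynomial in $RJB/\gamma$ and in the bit-length of the history. Then a side $b$ with
$X_b=\emptyset$ can be found in time $(2RJB/\gamma)^{O(R)}$.
\end{lemma}

\prf

Round the entries of every cut towards $0$ to multiples of $\gamma/(2RJB)$. The margin
stays at least $\gamma/2$. Put $\gamma_r:=\gamma/4+r\gamma/(4R)$. By downward induction
on $r$ we define a procedure that, on a history $h$ of $r$ rounds, returns a cut with
margin $\gamma_r$ involving only those $r$ rounds. For $r=R$ we have just described it.

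Let $r<R$, and put $\xi:=\gamma/(4RJ)$ and $U:=(4RJB/\gamma)^2$. The procedure keeps
tentative answers $\beta^0,\beta^1\in[0,B]^J$ for round $r+1$, initially zero, and
repeats the following step.
\begin{itemize}
\item {\em Call the procedure on $h$ extended by $\beta^0,\beta^1$. Let it return side $b$
and vector $(c,c^*)$, where $c^*$ is the part belonging to round $r+1$. Replace $\beta^b$
by the point of $[0,B]^J$ nearest to $\beta^b+\xi c^*$.}
\end{itemize}
As soon as some side $b$ has been returned $U$ times, the procedure returns $b$ and the
average of the $U$ corresponding vectors $c$.

Number these $U$ calls by $t$ and fix $x\in X_b$. The vector $f\in[0,B]^J$ of values at $x$
of the questions of round $r+1$ is the same in all calls, because the questions depend only
on $h$. Projection onto a convex set containing $f$ does not increase the distance to $f$, so
$$
\|\beta^b_{t+1}-f\|_2^2\ \leq\ \|\beta^b_t-f\|_2^2-2\xi\ip{c^*_t}{f-\beta^b_t}+\xi^2J\ .
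$$
Summing over $t$ gives
$$
\frac1U\sum_t\ip{c^*_t}{f-\beta^b_t}\ \leq\ \frac{JB^2}{2\xi U}+\frac{\xi J}{2}
\ =\ \frac{\gamma}{4R}\ .
$$
Hence the average of the $U$ cuts, with its last part deleted, has margin at least
$\gamma_{r+1}-\gamma/(4R)=\gamma_r$.

For $r=0$ we obtain a side $b$ such that $0\geq\gamma/4$ for all $x\in X_b$. That is,
$X_b=\emptyset$. The recursion has at most $(2U)^R$ leaves, and all numbers in it have the
common denominator $(4RJ/\gamma)(2RJB/\gamma)U^R$.

\qed

Note that no question is ever evaluated. The questions have only to be well defined, and
the algorithm has to know enough inequalities that they satisfy.

\section{The questions} \label{questions}

We return to the sets $X_0$ and $X_1$ of Section \ref{unary}. For a fixed index $v\leq M$,
an element of either side determines a set $S\subseteq\Lambda$: on side $0$ it is the set of
true literals and on side $1$ it is $C_v$. The monomial $m_{C_v}$ equals $1$ iff the two sets
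are disjoint.

The idea of the protocol is this. The two sides share a non-negative unit vector $u$,
initially uniform. If it can, a side replaces $u$ by a random vector from a public dictionary
whose mean exceeds $u$ by a constant factor at every element of $S$. At a common element the
coordinate of $u$ then grows in expectation, but it starts at $N^{-1/2}$ and never exceeds $1$.
So with probability $\Omega(N^{-1/2})$ both sides soon get stuck. By duality a stuck side has a
vector supported on $S$ that correlates with no dictionary vector much better than with $u$.
We choose the dictionaries so that the two such vectors almost always have inner product
close to $1$. Then the sets intersect.

\subsection{Parameters}

Let $\lambda:=\log_2 s$ and $\delta:=s^{-c}$, where $c$ is an absolute constant fixed in
Lemma \ref{contradiction}. Put
$$
\kappa:=1.07\ ,\qquad \theta:=\frac1{2\sqrt N}\ ,\qquad
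\Delta:=\lceil\theta^{-1/2}\ln(4/\delta)\rceil\ ,\qquad D:=\lceil\Delta\lambda\rceil\ .
$$
Let $T$ be the least integer with $\kappa^{-T}\leq\theta$. Let $\ell$ be the least positive
multiple of $4$ such that, with $W:=2\ell$ and $V:=\lceil 50W\ln N\rceil$,
\begin{equation} \label{ell}
8TV^2N^2(\ell+1)\,0.72^\ell\ \leq\ \delta\ .
\end{equation}
Then $T,\ell,W=O(\lambda)$, $V=O(\lambda^2)$ and $D=O(n^{1/4}\lambda^2)$.
For a vector $z\in\RR^\Lambda$ and a tuple $I=(i_1,\dots,i_j)\in\Lambda^j$ we write
$z^I:=z_{i_1}\cdots z_{i_j}$, and $Ii$ for $I$ extended by $i$.

\subsection{The protocol trees}

For every $v\leq M$ we build a tree of depth $T$. A node carries a unit vector
$u\in\RR^\Lambda_{\geq0}$ and two {\bf weights} $a:X_0\rightarrow[0,1]$ and
$a':X_1\rightarrow[0,1]$. At the root $u_i=N^{-1/2}$ for all $i$, and $a=a'=1$.
Nodes of depth less than $T$ are {\bf inner}. All nodes of the same depth, in all trees, are
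processed in parallel.

We describe how side $0$ is questioned at an inner node. Side $1$ is treated in the same way
and its objects are primed. The side has a {\bf dictionary}, a list of non-negative unit
vectors, which initially consists of the standard basis of $\RR^\Lambda$. For an element of the
side with set $S$, call $y\in\RR_{\geq 0}^\Lambda$ {\bf feasible} if
$$
\mathrm{supp}(y)\subseteq S\cap\mathrm{supp}(u)\ ,\quad \ip{y}{u}=1\ ,\quad
\ip{y}{d}\leq\kappa\ \mbox{ for all $d$ in the current dictionary.}
$$
A feasible $y$ has entries at most $\kappa$, and $(y_iu_i)_i$ is a probability distribution.
There is one round for each pair $(k,t)$ with $1\leq k\leq V$ and $0\leq t\leq W$, taken in the
lexicographic order.
\begin{enumerate}
\item Let $y_{k,t}$ be the feasible vector for which the distribution $(y_iu_i)_i$ has maximum
entropy, or $0$ if no vector is feasible. Let $z_{k,t}$ be the coordinatewise minimum of
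$y_{k,0},\dots,y_{k,t}$. These are vector-valued functions on the side.

\item Ask the questions $a\,z_{k,t}^I$ for all tuples $I$ of length at most $\ell$. Call the
answers $m_{k,t}(I)$.

\item For every $I$ of length less than $\ell$ append to the dictionary the unit vector
$d_{k,t,I}$ in the direction of $(m_{k,t}(Ii))_{i\in\Lambda}$. If this vector is zero, append the
first basis vector.
\end{enumerate}

\begin{lemma} \label{alternative}
After these rounds there are functions $z_i$ with values in $[0,2]$, for $i\in\Lambda$, and $p_d$
with values in $[0,1]$, for $d$ in the dictionary, such that the following holds everywhere on the
side. Here $\sigma:=\ip{z}{u}$ and $S_i$ is the indicator of $i\in S$.
\begin{equation} \label{alt1}
\sigma^2=\sigma\ ,\qquad \sigma+\sum_dp_d=1\ ,\qquad z_i\leq 2S_i\ ,
\end{equation}
\begin{equation} \label{alt2}
S_i\Big(\sum_dp_d\,d_i-\kappa(1-\sigma)u_i\Big)\ \geq\ 0\ ,
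\end{equation}
\begin{equation} \label{alt3}
z^I\ \leq\ (10/9)^\ell\sum_{k\leq V}z_{k,W}^I\qquad\mbox{for } I\in\Lambda^\ell\ .
\end{equation}
\end{lemma}

\prf

Suppose first that no vector is feasible for the final dictionary. Put $z:=0$. If
$S\cap\mathrm{supp}(u)$ is empty, let $p$ be any distribution on the dictionary. Otherwise consider
the simplex of non-negative $y$ supported on this set with $\ip{y}{u}=1$. Each of its points has
$\ip{y}{d}>\kappa$ for some $d$. By the minimax theorem there is a distribution $p$ with
$\ip{y}{\sum_dp_dd}\geq\kappa$ on the whole simplex. At its vertices this is (\ref{alt2}).

Now suppose that a feasible vector exists; we say that the element is {\bf stuck}. Put $p:=0$. The
feasible sets in the successive rounds are non-empty, convex and decreasing. Hence the entropies of
the distributions $\mu_{k,t}:=(y_{k,t,i}\,u_i)_i$ do not increase, and they lie in $[0,\ln N]$. Take
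the first $k$ for which the entropy drops by at most $(\ln N)/V$ between $t=0$ and $t=W$.

If $\mu$ maximizes entropy on a convex set containing $\mu^*$, then the relative entropy
$\mathrm{KL}(\mu^*\|\mu)$ is at most the entropy of $\mu$ minus the entropy of $\mu^*$
(Csisz\'ar \cite{Csi}). By the inequalities of Pinsker and Cauchy-Schwarz,
$$
\sum_{t<W}\tfrac12\|\mu_{k,t}-\mu_{k,t+1}\|_1\ \leq\ \sqrt{\frac{W\ln N}{2V}}\ \leq\ \frac1{10}\ .
$$
Therefore $\ip{z_{k,W}}{u}=\sum_i\min_t\mu_{k,t}(i)\geq 9/10$. Put
$z:=z_{k,W}/\ip{z_{k,W}}{u}$. Then $\sigma=1$ and $z\leq\frac{10}9z_{k,W}$, and all the statements
follow.

\qed

The node has one child for each entry of each of the two dictionaries. The child belonging to an
entry $d$ carries the vector $d$ and the weights
$$
(a\,p_d,\ a')\quad\mbox{if $d$ comes from side $0$,}\qquad
(a\,\sigma,\ a'p'_d)\quad\mbox{if $d$ comes from side $1$.}
$$
In words: side $0$ moves unless it is stuck, then side $1$ moves unless it is stuck, and if both are
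stuck the protocol accepts. Dictionaries have $2^{O(\lambda^2)}$ entries and so the trees have
$2^{O(\lambda^3)}$ nodes in total.

\subsection{The last round and the tests}

We now introduce formal {\bf variables}, each naming a non-negative function on its side. Side $0$
has the $x_i$ and the $z_i$, $p_d$ of all inner nodes. Side $1$ has the $C_{v,i}$, the $z'_i$, $p'_d$
of all inner nodes, and the positive and negative parts $c_{kv}^\pm$ and $e_\rho^\pm$ of the
coefficients in (\ref{identity}). From now on $\sigma$ and $\sigma'$ denote the linear forms
$\ip{z}{u}$ and $\ip{z'}{u}$, and the weights $a$ and $a'$ are polynomials. In the tree of $v$ the
indicator $S_i$ is $x_i$ on side $0$ and $C_{v,i}$ on side $1$.

The {\bf constraints} are the following polynomial inequalities, written as $g\geq0$. An equation
counts as two inequalities. Each constraint has degree at most $2$ and holds everywhere on its side.
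\begin{itemize}
\item All variables and all $\sigma,\sigma'$ are non-negative, and $x_i\leq1$, $C_{v,i}\leq1$ and
$e^\pm_\rho\leq M$.

\item (\ref{alt1}) and (\ref{alt2}), for both sides and all inner nodes.

\item On side $0$: $x_i^2=x_i$, $x_i+x_{\bar i}=1$, and $\sum_{i\in A}x_i\geq1$ for $A\in\varphi$.

\item On side $1$: the coefficient of every monomial in $F$ on the left of (\ref{identity}) is zero,
where $c_{kv}=c^+_{kv}-c^-_{kv}$ and $e_\rho=e^+_\rho-e^-_\rho$. Further, $e_\rho^\pm\cdot l\geq0$ for
each linear inequality $l\geq0$ in the legality condition of $\rho$.
\end{itemize}
Write $\|q\|$ for the sum of the absolute values of the coefficients of a polynomial $q$. Fix an
integer $H=2^{O(\lambda^3)}$ that exceeds $1/\delta$, $N^{\ell+T}$, ten times the number of nodes, the
numbers of variables and of constraints, and $\|g\|$ for all constraints $g$.

Let $C_0$ and $C_1$ be absolute constants, to be chosen in this order in Section \ref{answers}, and put
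$\gamma:=H^{-C_1D}$. In the last round each side is asked for all monomials in its variables of degree
at most $4C_0D$. The answers define linear functionals $L$ (side $0$) and $L'$ (side $1$) on polynomials
of that degree. We apply the following {\bf tests}, stated for side $0$, to both sides.
\begin{enumerate}
\item[(T1)] $|L(1)-1|\leq\gamma$.

\item[(T2)] At every inner node, each of the following holds up to an additive error $\gamma$, for all
indices for which it makes sense:
\begin{gather}
0\leq L(a)\leq1\ ,\qquad m_{k,t}(I)\leq2^{|I|}L(a)\ ,\label{t1}\\
m_{k,t+1}(I)\leq m_{k,t}(I)\ ,\label{t2}\\
\sum_i (d_{k,t,I})_i\ m_{k,t+1}(Ii)\ \leq\ \kappa\ m_{k,t+1}(I)\ ,\label{t3}\\
0\leq L(az^I)\leq(10/9)^\ell\sum_km_{k,W}(I)\qquad(I\in\Lambda^\ell)\ .\label{t4}
\end{gather}

\item[(T3)] For every product $g$ of at most $C_0D$ constraints, the matrix with entries $L(g\,q_1q_2)$,
indexed by monomials $q_1,q_2$ of degree at most $C_0D$, has no eigenvalue below $-\gamma$.
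\end{enumerate}

\begin{lemma} \label{cutlemma}
The interrogation has $R=O(\lambda^4)$ rounds and $J,B\leq H^{O(D)}$. If some test fails, a cut with margin
$\gamma H^{-O(D)}$ can be computed in time polynomial in $H^D$ and in the bit-length of the history.
\end{lemma}

\prf

We have $R=TV(W+1)+1$, and the bounds on $J$ and $B$ are clear; rounds with fewer questions are padded by
zero functions.

Replace the answers by the values of the questions at an arbitrary element of the side. Then all tests
hold with no error. For (\ref{t3}) this is because $z_{k,t+1}\leq y_{k,t+1}$, and $y_{k,t+1}$ is either
zero or feasible for a dictionary containing $d_{k,t,I}\geq 0$. For (\ref{t4}) it follows from
(\ref{alt3}), and for (T3) from $g\,q^2\geq0$. The other cases are immediate.

Hence a failed test yields an affine function $\psi$, with coefficients at most $H^{O(D)}$, that is
non-negative on $f^b(X_b)$ and satisfies $\psi(\alpha^b)<-\gamma$. In the case of (T3) it is $L(gq^2)$ for
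a unit eigenvector $q$. The linear part of $\psi$, scaled into $[-1,1]^{RJ}$, is a cut. There are $H^{O(D)}$
tests, and their coefficients are explicit expressions in the answers and in square roots of rational
numbers. Computing them, and the eigenvectors, to precision $\gamma H^{-O(D)}$ loses at most half of the
margin.

\qed

\section{The answers} \label{answers}

We shall show that some test always fails. Assume throughout this section that all tests are passed.

Put $\eta:=1/H$. Call a quantity {\bf negligible} if its absolute value is at most $\gamma H^{O(D)}$, where the
implicit constant may depend on $C_0$ but not on $C_1$. We choose $C_1$ so large that all negligible
quantities below are at most $\eta^2/100$ in absolute value.

\subsection{Certified inequalities}

Define a linear functional $\LL$ on polynomials in the variables of both sides by
$\LL(qq'):=L(q)L'(q')$, for $q$ in the variables of side $0$ and $q'$ in those of side $1$.

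Call a polynomial $f$ {\bf certified}, written $f\succeq0$, if $f=\sum_rq_r^2g_r$, where every $g_r$ is a product
of $O(D)$ constraints of either side, $\deg q_r=O(D)$ and $\sum_r\|q_r\|^2\leq H^{O(D)}$. We write
$f_1\preceq f_2$ for $f_2-f_1\succeq0$, and $f_1\equiv f_2$ if also $f_2\preceq f_1$. A product of two certified
polynomials is certified, and so is a sum of $H^{O(1)}$ of them. If $g=0$ is a constraint then $qg\equiv0$ for
every $q$ of degree $O(D)$ with $\|q\|\leq H^{O(D)}$, because $4q=(q+1)^2-(q-1)^2$.

These rules will be nested only to a fixed depth. Hence one absolute constant $C_0$ bounds all the implicit
constants in the certificates below, and this is the constant used in the last round.

\begin{lemma} \label{sound}
If $f\succeq0$ then $\LL(f)$ is non-negative up to a negligible error.
\end{lemma}

\prf

Let $g$ and $g'$ be products of constraints of sides $0$ and $1$. Then $\LL(q^2gg')$ is the value, on the
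coefficient vector of $q$, of the quadratic form given by the tensor product of the two matrices in (T3). Both
matrices have their eigenvalues in $[-\gamma,H^{O(D)}]$. So the eigenvalues of the tensor product are at least
$-\gamma H^{O(D)}$.

\qed

We also need two classical facts about a real univariate polynomial $\psi(y)$ of even degree $k$, cf.
\cite[Sec.1.21]{Sze}. If $\psi\geq0$ on $\RR$ then it is a sum of two squares. If $\psi\geq0$ on $[y_0,1]$, where
$0\leq y_0\leq1/2$, then by the theorem of Luk\'acs
\begin{equation} \label{lukacs}
\psi\ =\ q_0^2+q_1^2\,(y-y_0)(1-y)
\end{equation}
with both summands of degree at most $k$. In either case the squares are $O(\max_{[0,1]}|\psi|)$ on an interval
of length $1/6$ inside $[0,1]$. Hence their norms are at most $2^{O(k)}\max_{[0,1]}|\psi|$.

\subsection{Stuck elements have small moments}

For an inner node put $\hat a:=L(a)+2\eta$ and $\hat a':=L'(a')+2\eta$. By (\ref{t1}) both numbers are at least
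$\eta$. We state the next two lemmas with the Euclidean norm on tensors.

\begin{lemma} \label{moments}
At every inner node the tensor $G:=(L(az^I))_{I\in\Lambda^\ell}$ satisfies
$$
\|G\|_2\ \leq\ 2VN\cdot1.2^\ell\,\hat a\ ,
$$
and the same holds for side $1$.
\end{lemma}

\prf

Fix $k$ and write $m_t^j$ for the non-negative tensor $(m_{k,t}(I))_{I\in\Lambda^j}$. For $1\leq j\leq\ell$ and $t<W$
we have, up to negligible errors,
\begin{align*}
\|m_{t+1}^j\|_2^2\ &\leq\ \ip{m^j_t}{m^j_{t+1}}\\
&=\ \sum_{I\in\Lambda^{j-1}}\|(m_{k,t}(Ii))_i\|_2\ \sum_i(d_{k,t,I})_i\ m_{k,t+1}(Ii)\\
&\leq\ \kappa\sum_{I\in\Lambda^{j-1}}\|(m_{k,t}(Ii))_i\|_2\ m_{k,t+1}(I)\\
&\leq\ \kappa\,\|m_t^j\|_2\,\|m_{t+1}^{j-1}\|_2\ ,
\end{align*}
using in turn (\ref{t2}), the definition of $d_{k,t,I}$, (\ref{t3}) and Cauchy-Schwarz. Put
$A_{t,j}:=\max(\|m_t^j\|_2,\hat a)$. The error is at most $\hat a^2/100$, and so
$$
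A_{t+1,j}^2\ \leq\ 1.08\,A_{t,j}\,A_{t+1,j-1}\ .
$$
By (\ref{t1}) we have $A_{t,0}=\hat a$ and $A_{0,j}\leq(2\sqrt N)^j\hat a\leq N^j\hat a$. Thus the numbers
$b_{t,j}:=\log_N\big(A_{t,j}/(1.08^j\hat a)\big)$ satisfy
$$
b_{t,0}=0\ ,\qquad b_{0,j}\leq j\ ,\qquad b_{t+1,j}\leq\tfrac12(b_{t,j}+b_{t+1,j-1})\ .
$$
Induction on $t+j$ gives $b_{t,j}\leq2^j(2/3)^t$. In particular, $b_{W,\ell}\leq(8/9)^\ell\leq1$, i.e.
$\|m_W^\ell\|_2\leq N\cdot1.08^\ell\,\hat a$.

This holds for each of the $V$ values of $k$. Now apply (\ref{t4}) and the triangle inequality, noting that
$1.08\cdot10/9=1.2$.

\qed

From now on $j:=\ell/2$, which is an even number. For an inner node define the polynomials
$$
w:=aa'\ ,\qquad \omega:=\sigma\sigma'\ ,\qquad \zeta:=\ip{z}{z'}\ ,\qquad
\varepsilon:=w\,\omega^j(\zeta-\omega)^j\ .
$$
Here $w$ is the probability of reaching the node and $w\omega$ is the probability of accepting there. The polynomial
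$\varepsilon$ is an upper bound for the probability of accepting there when the two sets are disjoint.

\begin{lemma} \label{concentration}
At every inner node $\LL(\varepsilon)\leq4V^2N^2(\ell+1)\,0.72^\ell\,\hat a\hat a'$.
\end{lemma}

\prf

Let $z^\perp:=z-\sigma u$ be the component of $z$ orthogonal to $u$, and let
$G^\perp:=L\big(a\,\sigma^j(z^\perp)^{\otimes j}\big)$, with $L$ applied entrywise. Define $z'^\perp$, $G'$ and
$G'^\perp$ in the same way for side $1$. As $\zeta-\omega=\ip{z^\perp}{z'^\perp}$, we have
$$
\LL(\varepsilon)\ =\ \ip{G^\perp}{G'^\perp}\ .
$$
Expand $G=L(a(z^\perp+\sigma u)^{\otimes\ell})$ by choosing one of the two summands in each of the $\ell$ positions.
The $2^\ell$ resulting tensors are pairwise orthogonal. Those with $z^\perp$ in exactly $j$ positions have norm
$\|G^\perp\|_2$. Therefore
$$
\|G^\perp\|_2^2\ \leq\ \binom{\ell}{j}^{-1}\|G\|_2^2\ \leq\ (\ell+1)2^{-\ell}\|G\|_2^2\ ,
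$$
and similarly for side $1$. The statement follows from Cauchy-Schwarz and Lemma \ref{moments}, since
$1.2^2/2=0.72$.

\qed

\subsection{Approximating wide monomials}

For $v\leq M$ define, with the first two sums over the inner nodes of the tree of $v$,
$$
Y_v:=\sum w\omega\ ,\qquad E_v:=\sum\varepsilon\ ,\qquad Z_v:=\sum_{i\in\Lambda}x_iC_{v,i}\ .
$$
Thus $Y_v$ is the acceptance probability and $Z_v$ is the number of true literals in $C_v$.

\begin{lemma} \label{protocol}
For every $v\leq M$:
\begin{enumerate}
\item $0\preceq Y_v\preceq1$,
\item $x_iC_{v,i}(Y_v-\theta)\succeq0$ for all $i\in\Lambda$,
\item $E_v\succeq0$ and $Y_v\preceq E_v+4jZ_v$,
\item $\LL(E_v)\leq\delta$.
\end{enumerate}
\end{lemma}

\prf

Every $w$ and $\omega$ is a product of constraints, so $Y_v\succeq0$. At an inner node, by (\ref{alt1}),
$$
w\omega+\sum_{\mathrm{children}}w\ =\ w\Big(\sigma\sigma'+\sum_dp_d+\sigma\sum_dp'_d\Big)\ \equiv\ w\ .
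$$
Summing over the nodes of depth less than $t\leq T$ gives
\begin{equation} \label{conservation}
\sum_{\mathrm{depth}<t}w\omega+\sum_{\mathrm{depth}=t}w\ \equiv\ 1\ .
\end{equation}
For $t=T$ this proves item 1.

For item 2 fix $i$ and give a node of depth $t$ the potential $\Phi:=\kappa^{-t}u_i\,w$. Use (\ref{alt2}) for side $0$
multiplied by $C_{v,i}w$, and for side $1$ multiplied by $x_i\sigma w$. At an inner node this gives
\begin{align*}
x_iC_{v,i}\sum_{\mathrm{children}}\Phi\ &\succeq\ x_iC_{v,i}\,\Phi\,\big((1-\sigma)+\sigma(1-\sigma')\big)\\
&=\ x_iC_{v,i}\,(\Phi-\Phi\omega)\ \succeq\ x_iC_{v,i}\,(\Phi-w\omega)\ ,
\end{align*}
because $\kappa^{-t}u_i\leq1$. Sum this over all inner nodes. The root has potential $2\theta$. By (\ref{conservation})
the potentials of the nodes of depth $T$ have sum $\preceq\kappa^{-T}\leq\theta$. Item 2 follows.

As $j$ is even, each $\varepsilon$ is $w$ times a square, and so $E_v\succeq0$. The polynomial $(1-y)^j-1+jy$ is
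non-negative on $\RR$ and hence it is a sum of two squares. Therefore
$$
\omega\ \preceq\ \omega(1-\zeta)^j+j\omega\zeta\ .
$$
By (\ref{alt1}) we have $\omega^2\equiv\omega$. The difference of $\omega(1-\zeta)^j$ and $\omega^j(\zeta-\omega)^j$ is a
multiple of $\omega^2-\omega$, and so the two are equivalent. Also $\zeta\preceq4Z_v$, because
$$
4x_iC_{v,i}-z_iz'_i\ =\ 2C_{v,i}(2x_i-z_i)+z_i(2C_{v,i}-z_i')\ .
$$
Multiplying by $w$ and summing over the inner nodes we get $Y_v\preceq E_v+4jZ_vY_v\preceq E_v+4jZ_v$. This is item 3.

Finally, (\ref{t1}) implies $\hat a\hat a'\leq\LL(w)+5\eta$. By (\ref{conservation}) the sum of $w$ over the inner nodes is
$\preceq T$, and there are fewer than $H/10$ nodes. Lemma \ref{sound} thus gives $\sum\hat a\hat a'\leq2T$. Item 4 follows
from Lemma \ref{concentration} and (\ref{ell}).

\qed

Let $\mathrm{Ch}_\Delta$ be the Chebyshev polynomial of degree $\Delta$ and put
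$$
\chi(y)\ :=\ \left(\mathrm{Ch}_\Delta\Big(\frac{1+\theta-2y}{1-\theta}\Big)\Big/\,
\mathrm{Ch}_\Delta\Big(\frac{1+\theta}{1-\theta}\Big)\right)^2\ .
$$
Then $\chi(0)=1$ and $0\leq\chi\leq1$ on $[0,1]$. The denominator is at least $\frac12e^{2\Delta\sqrt\theta}$, so
$\chi\leq\delta$ on $[\theta,1]$. By Markov's inequality for derivatives, $1-\chi(y)\leq K_0y$ on $[0,1]$ with
$K_0:=8\Delta^2$. Put $K_1:=4jK_0$. Our approximation of the monomial $m_{C_v}$ is
$$
P_v\ :=\ \chi(Y_v)\ .
$$
It has degree $O(\Delta T)=O(D)$ and norm at most $H^{O(D)}$.

\begin{lemma} \label{approx}
For every $v\leq M$:
\begin{equation} \label{properties}
0\preceq P_v\preceq1\ ,\qquad Z_vP_v\preceq N\delta\ ,\qquad 1-P_v\preceq K_0E_v+K_1Z_v\ .
\end{equation}
\end{lemma}

\prf

Apply (\ref{lukacs}) with $y_0=0$ to $\chi$, $1-\chi$ and $K_0y-1+\chi$, substitute $Y_v$, and use item 1 of Lemma
\ref{protocol}. This gives $0\preceq P_v\preceq1$ and $1-P_v\preceq K_0Y_v$. The third inequality now follows from item 3.

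Next apply (\ref{lukacs}) with $y_0=\theta$ to $\delta-\chi$, substitute $Y_v$ and multiply by $x_iC_{v,i}$. By items 1 and 2
we get $x_iC_{v,i}(\delta-P_v)\succeq0$. Summing over $i$ gives $Z_vP_v\preceq\delta Z_v\preceq N\delta$.

\qed

\begin{lemma} \label{contradiction}
If the constant $c$ in $\delta=s^{-c}$ is large enough, then no history passes all tests.
\end{lemma}

\prf

Put $\epsilon_0:=M(K_0+2K_1N)\delta$. Let $\rho$ be a relation and let $g$ be one of $e^+_\rho$, $e^-_\rho$, so that
$0\preceq g\preceq M$. We claim that, up to a negligible error,
\begin{equation} \label{claim}
|\LL(g\cdot\rho(P))|\ \leq\ 6\epsilon_0\ .
\end{equation}
In each case we use (\ref{properties}), the legality constraints of $\rho$, Lemma \ref{sound} and $\LL(E_v)\leq\delta$.

For (R1) we have $gZ_v\preceq0$, and so $0\preceq g(1-P_v)\preceq MK_0E_v$.

For (R2) we have $g\preceq g\sum_{i\in A}x_i\preceq gZ_v$, and so $0\preceq gP_v\preceq gZ_vP_v\preceq MN\delta$.

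For (R3) write $1,2,3$ for $v_1,v_2,v_3$. Multiplying the legality constraints by the $x_i$ and summing gives
$$
gZ_1\preceq gZ_3\ ,\qquad gZ_2\preceq gZ_3\ ,\qquad gZ_3\preceq g(Z_1+Z_2)\ .
$$
Now
$$
P_3-P_1P_2\ =\ P_3(1-P_1)+P_1P_3(1-P_2)-P_1P_2(1-P_3)\ .
$$
Each of the three products is certified after multiplication by $g$, and
\begin{align*}
gP_3(1-P_1)\ &\preceq\ MK_0E_1+K_1gP_3Z_3\ \preceq\ M(K_0E_1+K_1N\delta)\ ,\\
gP_1P_3(1-P_2)\ &\preceq\ MK_0E_2+K_1gP_3Z_3\ \preceq\ M(K_0E_2+K_1N\delta)\ ,\\
gP_1P_2(1-P_3)\ &\preceq\ MK_0E_3+K_1gP_1P_2(Z_1+Z_2)\ \preceq\ M(K_0E_3+2K_1N\delta)\ .
\end{align*}
Hence $|\LL(g(P_3-P_1P_2))|\leq3\epsilon_0$, up to a negligible error.

For (R4) note that (\ref{properties}) also holds for the fixed clause $\{i\}$, with $Z:=x_i$, $P:=1-x_i$ and $E:=0$. So the
argument for (R3) applies to both summands in
$$
P_1-P_2-P_3\ \equiv\ \big(P_1(1-x_i)-P_2\big)+\big(P_1(1-x_{\bar i})-P_3\big)\ .
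$$
This proves (\ref{claim}).

The constraints of side $1$ say that all coefficients in (\ref{identity}) vanish. Substituting $P_v$ for $F_v$ we thus get
$$
1+\sum_k\Big(\sum_vc_{kv}P_v\Big)^2+\sum_\rho(e^+_\rho-e^-_\rho)\,\rho(P)\ \equiv\ 0\ .
$$
Apply $\LL$. The squares are certified and $\LL(1)$ is negligibly far from $1$. By (\ref{claim}) it follows that $12\epsilon_0$
times the number of relations is at least $1/2$. But this product is at most $s^{O(1)}\delta\log^3(1/\delta)$, with an exponent
that does not depend on $c$. For large $c$ this is a contradiction.

\qed

\section{Time and information} \label{time}

\noindent
{\bf Proof of Theorem \ref{main} :}

By Lemmas \ref{contradiction} and \ref{cutlemma}, for every complete history we can compute a cut with margin $H^{-O(D)}$. We have
$R=O(\lambda^4)$ and $D\log H=O(n^{1/4}\lambda^5)$. Lemma \ref{racelemma} thus finds $b$ with $X_b=\emptyset$ in time
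$$
H^{O(DR)}\ =\ \exp\big(O(n^{1/4}\lambda^9)\big)\ .
$$
If $b=0$ then $\varphi$ is unsatisfiable. If $b=1$ then $\us(\varphi)>s$, by Lemma \ref{normal}.

\qed

The algorithm need not be told $s$, and its computations are themselves proofs.

\begin{corollary} \label{search}
There is a proof search algorithm $(A,Q)$ such that for every unsatisfiable CNF $\varphi$ in $n$ variables, with
$s:=|\varphi|+\us(\varphi)$,
$$
time_A(\neg\varphi)\ \leq\ \exp\big(O(n^{1/4}\log^9s)\big)
\qquad\mbox{and}\qquad
i_Q(\neg\varphi)\ \leq\ O(n^{1/4}\log^9s)\ .
$$
\end{corollary}

\prf

A $Q$-proof is either a truth-table proof, or a computation of the algorithm of Theorem \ref{main} that ends with the statement
``$\varphi$ is unsatisfiable''. In the second case it is a proof of $\neg\varphi$. This is a proof system because the statement
is always true.

On input $\neg\varphi$, algorithm $A$ tries the parameters $|\varphi|,2|\varphi|,4|\varphi|,\dots$ until it obtains such a
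computation, and it prints the computation. This happens at the latest when the parameter reaches $\us(\varphi)$. In parallel, $A$
computes the truth table of its input, which makes it halt on all inputs. The second bound follows from the first, since
$Kt(A(\tau)|\tau)\leq\log time_A(\tau)+O(1)$, cf. \cite[Lemma 3.3]{Kra}.

\qed

By \cite[Lemma 3.4]{Kra} universal search for $Q$ runs in time $2^{O(i_Q(\tau))}$, and so it achieves the same bound.

\section{Proof complexity remarks} \label{remarks}

\subsection{Systems covered}

A Nullstellensatz refutation is a sum-of-squares refutation with no squares. A Sherali-Adams refutation has non-negative multiples
of monomials in place of the squares. A monomial differs from its square by multiples of the axioms $x_i^2-x_i$, so in both cases the
unary size grows only polynomially under the translation. This holds with separate variables for negative literals and with no bound
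on the degree.

A reversible resolution refutation starts with a multiset of clauses of $\varphi$. It repeatedly replaces a clause $C$ by the pair
$C\cup\{i\}$, $C\cup\{\bar i\}$, or such a pair by $C$, until the empty clause appears. Adding up the steps gives a Sherali-Adams
refutation of polynomial unary size. The system is a form of MaxSAT resolution; see G\"o\"os et al. \cite{Goos}, who also relate these
three systems to classes of total search problems.

Consequently all three systems are weakly automatizable in time $\exp(n^{1/4+o(1)})$ on formulas with refutations of quasi-polynomial
size.

\subsection{Degree}

Theorem \ref{main} makes no claim about the degree needed to refute $\varphi$ in its original variables. The polynomials $P_v$ have low
degree in the variables $z_i$ and $p_d$, and these are defined by optimization problems that depend on the history. Different branches of
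the recursion in Lemma \ref{racelemma} use different variables. When the recursion returns from a round, averaging eliminates the
variables introduced in it.

\subsection{Where the exponent comes from}

The gap $\theta$ is of the order of the coordinates of the uniform unit vector in $\RR^\Lambda$, and amplifying it costs degree about
$\theta^{-1/2}$. All other parameters of the protocol are polylogarithmic. We made no attempt to reduce the power of $\log s$.

\section{Concluding remarks} \label{conclusion}

Our result is an upper bound for one class of formulas. It does not decide whether an optimal proof search algorithm exists, and it does not
give the lower bounds for $i_P$ asked for in \cite[Problem 5.1]{Kra}.

It also falls short of general resolution. We obtain each relation of the unknown proof only up to an additive error, and in Lemma
\ref{contradiction} these errors are multiplied by the coefficients. The usual translation of resolution into Sherali-Adams has exponentially
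large coefficients, and by \cite{Goos} no efficient translation with unary coefficients exists. The trade-offs quoted in the Introduction do not
depend on coefficients, so for resolution they are not improved here.

\begin{problem}
Is there $\epsilon>0$ such that resolution is weakly automatizable in time $\exp(n^{1/2-\epsilon})$ on formulas with refutations of polynomial
size? Can the exponent $1/4$ in Theorem \ref{main} be replaced by $o(1)$?
\end{problem}

Lemma \ref{racelemma} applies to any two sets, and in particular to the sets of witnesses of any disjoint NP pair. For both questions it would
suffice to find a suitable interrogation with few rounds.

\begin{thebibliography}{99}

\bibitem{AtsBon}
A.~Atserias and M.~L.~Bonet, On the automatizability of resolution and related propositional proof systems,
{\em Information and Computation}, 189(2), (2004), pp.182--201.

\bibitem{AtsHak}
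A.~Atserias and T.~Hakoniemi, Size-degree trade-offs for sums-of-squares and Positivstellensatz proofs,
in: {\em Proc. 34th Computational Complexity Conference}, (2019).

\bibitem{AtsMul}
A.~Atserias and M.~M\"uller, Automating resolution is NP-hard, {\em J. ACM}, 67(5), (2020).

\bibitem{BFS}
L.~Babai, P.~Frankl and J.~Simon, Complexity classes in communication complexity theory,
in: {\em Proc. 27th FOCS}, (1986), pp.337--347.

\bibitem{BSW}
E.~Ben-Sasson and A.~Wigderson, Short proofs are narrow -- resolution made simple,
{\em J. ACM}, 48(2), (2001), pp.149--169.

\bibitem{BGK}
R.~Bottesch, D.~Gavinsky and H.~Klauck, Correlation in hard distributions in communication complexity,
arXiv:1508.05189, (2015).

\bibitem{CEI}
M.~Clegg, J.~Edmonds and R.~Impagliazzo, Using the Groebner basis algorithm to find proofs of unsatisfiability,
in: {\em Proc. 28th STOC}, (1996), pp.174--183.

\bibitem{CooRec}
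S.~A.~Cook and R.~A.~Reckhow, The relative efficiency of propositional proof systems,
{\em J. Symbolic Logic}, 44(1), (1979), pp.36--50.

\bibitem{Csi}
I.~Csisz\'ar, $I$-divergence geometry of probability distributions and minimization problems,
{\em Annals of Probability}, 3(1), (1975), pp.146--158.

\bibitem{FeiKil}
U.~Feige and J.~Kilian, Making games short, in: {\em Proc. 29th STOC}, (1997), pp.506--516.

\bibitem{Goos}
M.~G\"o\"os, A.~Hollender, S.~Jain, G.~Maystre, W.~Pires, R.~Robere and R.~Tao,
Separations in proof complexity and TFNP, in: {\em Proc. 63rd FOCS}, (2022).

\bibitem{Hak}
T.~Hakoniemi, Feasible interpolation for polynomial calculus and sums-of-squares,
in: {\em Proc. 47th ICALP}, (2020).

\bibitem{HMST}
Z.~Hunter, A.~Milojevi\'c, B.~Sudakov and I.~Tomon,
Communication complexity of disjointness under product distributions, arXiv:2603.19490, (2026).

\bibitem{IPS}
R.~Impagliazzo, P.~Pudl\'ak and J.~Sgall, Lower bounds for the polynomial calculus and the Gr\"obner basis algorithm,
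{\em Computational Complexity}, 8(2), (1999), pp.127--144.

\bibitem{Kea}
M.~Kearns, Efficient noise-tolerant learning from statistical queries,
{\em J. ACM}, 45(6), (1998), pp.983--1006.

\bibitem{KLM}
Z.~Kelley, S.~Lovett and R.~Meka, Explicit separations between randomized and deterministic number-on-forehead
communication, in: {\em Proc. 56th STOC}, (2024).

\bibitem{KelMek}
Z.~Kelley and R.~Meka, Strong bounds for 3-progressions, in: {\em Proc. 64th FOCS}, (2023).

\bibitem{KliSer}
A.~Klivans and R.~Servedio, Learning DNF in time $2^{\tilde O(n^{1/3})}$,
{\em J. Computer and System Sciences}, 68(2), (2004), pp.303--318.

\bibitem{Kra}
J.~Kraj\'{\i}\v{c}ek, Information in propositional proofs and algorithmic proof search,
{\em J. Symbolic Logic}, 87(2), (2022); arXiv:2104.04711.

\bibitem{PitSeg}
T.~Pitassi and N.~Segerlind, Exponential lower bounds and integrality gaps for tree-like Lov\'asz-Schrijver procedures,
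{\em SIAM J. Computing}, 41(1), (2012), pp.128--159.

\bibitem{Pot}
A.~Potechin, Sum of squares bounds for the ordering principle,
in: {\em Proc. 35th Computational Complexity Conference}, (2020).

\bibitem{Pud}
P.~Pudl\'ak, On reducibility and symmetry of disjoint NP pairs,
{\em Theoretical Computer Science}, 295, (2003), pp.323--339.

\bibitem{Raz}
A.~A.~Razborov, On provably disjoint NP-pairs, ECCC report TR94-006, (1994).

\bibitem{dR}
S.~F.~de Rezende, M.~G\"o\"os, J.~Nordstr\"om, T.~Pitassi, R.~Robere and D.~Sokolov,
Automating algebraic proof systems is NP-hard, in: {\em Proc. 53rd STOC}, (2021).

\bibitem{Sze}
G.~Szeg\H{o}, {\em Orthogonal polynomials}, 4th ed., American Mathematical Society, (1975).

\bibitem{UezSon}
Y.~Uezato and S.~Sonoda, Uniform subexponential $\mathrm{TC}^0$-Frege refutations of CNFs,
arXiv:2612.06123, (2026).

\bibitem{Zin}
M.~Zinkevich, Online convex programming and generalized infinitesimal gradient ascent,
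in: {\em Proc. 20th ICML}, (2003), pp.928--936.

\end{thebibliography}

\end{document}
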